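\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\MS}{\mathcal{MS}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cJ}{\mathcal J}
\newcommand{\RG}{\mathcal{RG}}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\ua}{\underline a}
\newcommand{\ub}{\underline b}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Mon}{\operatorname{Mon}}
\newcommand{\per}{\operatorname{per}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
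\newtheorem{conj}[Theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\title{Volumes of moduli spaces of spherical surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that moduli spaces of spherical surfaces with prescribed cone angles have finite symplectic volume, in every genus and for arbitrarily large angles. We write the volume as a finite sum over ribbon graphs, in which each graph enters through its number of integer metrics. For large angles, the volume is the product of Witten's volume of the space of flat connections and of the Kontsevich polynomial, up to an error that is two orders smaller. When some angles are multiples of $2\pi$, the Kontsevich polynomial also counts degenerate ribbon graphs, and we compute their contribution. As an application we find the limit law of the conformal structure of a random spherical surface with large angles.
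\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix integers $g\ge0$ and $n\ge1$ such that $2g-2+n>0$, and a vector $\ua=(a_1,\dots,a_n)$ of positive numbers. A \emph{spherical surface} of type $\ua$ is a closed oriented surface of genus $g$ with $n$ labeled points and a metric of curvature $1$, which has a conical point of angle $2\pi a_i$ at the $i$-th point and is smooth elsewhere. We write $\MS_{g,n}(\ua)$ for the moduli space of these surfaces, and we set
\[
d=6g-6+2n,\qquad |\ua|=a_1+\dots+a_n .
\]
By the Gauss--Bonnet formula this space is empty unless $|\ua|>2g-2+n$.

Suppose first that no $a_i$ is an integer. The monodromy of a spherical surface takes values in $SO(3)$. Unless it consists of rotations about a single axis, it provides $d$ local coordinates on the moduli space \cite{Luo,MP24}. Goldman's form \cite{Go84,GHJW} therefore induces a symplectic form on $\MS_{g,n}(\ua)$. The same construction in curvature $-1$ gives the Weil--Petersson form, and one may ask the same questions here: is the total volume finite, and how does it depend on the angles?

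The tools of the hyperbolic case are not available. There are no Fenchel--Nielsen coordinates, and a conformal class may contain several spherical metrics or none. The moduli space is in general not compact, and it may have many components \cite{MP19}. The space of monodromies is compact, and its volume $Z_{g,n}(\ua)$ was computed by Witten \cite{Wi}. However, the monodromy is only defined for marked surfaces, and the mapping class group acts ergodically on monodromies \cite{Go97}. So the two volumes are not related by the degree of a map.

In this paper we prove that the volume is always finite, and we give a formula for it as a sum over ribbon graphs (Theorem~\ref{thm:exact}). We deduce that
\begin{equation}\label{eq:intro}
\Vol\MS_{g,n}(\ua)=Z_{g,n}(\ua)\cdot\Big(N_{g,n}(\ua)+O\big(|\ua|^{d-2}\big)\Big)
\end{equation}
uniformly in $\ua$ (Theorem~\ref{thm:asym}). The factor $Z_{g,n}$ is periodic in the angles. The factor $N_{g,n}$ is the Kontsevich polynomial: it is homogeneous of degree $d$, and its coefficients are intersection numbers of $\psi$-classes. We also treat integer $a_i$. In that case some ribbon graphs counted by $N_{g,n}$ carry no spherical surface, and \eqref{eq:intro} holds after explicit terms are subtracted from $N_{g,n}$.

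We do not obtain a closed expression for the terms of order $d-2$ and lower, except for tori with one conical point; see Conjecture~\ref{conj}.

\subsection{Context}

The Weil--Petersson volumes of hyperbolic surfaces with boundary are Mirzakhani's polynomials \cite{Mi}, whose top-degree part is proportional to $N_{g,n}$. They were extended to small cone angles in \cite{DN} and to angles below $2\pi$ in \cite{AMN}. Sauvaget \cite{Sa24} proposed an extension to larger angles; see the survey \cite{CM}. For flat cone surfaces, volumes were defined by Veech \cite{Ve} and proved to be finite by Sauvaget \cite{Sa20}.

Less is known in positive curvature. If all angles are below $2\pi$, the genus is zero and the metric is determined by its conformal class \cite{LT}. The Weil--Petersson geometry of this case is studied in \cite{MW}, and its volumes in \cite{Ta}. For larger angles, Mondello and Panov \cite{MP16,MP19,MP24} studied the non-emptiness, the ends and the symplectic structure of the moduli space. Tori with one conical point are described in \cite{EMP}. We are not aware of an earlier finiteness theorem or growth estimate for general $g$ and $\ua$.

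Our method comes from the work of Duryev, Goujard and Yakovlev \cite{DGY} on Masur--Veech volumes. They reduce a volume to counts of lattice points in polytopes of metrics on ribbon graphs, and replace these counts by Kontsevich polynomials. They then identify the difference as a count of degenerate graphs, which they locate by means of \emph{static edges}. We follow the same steps. What makes this possible is that the spherical surfaces with a given monodromy and a given Voronoi graph are the points of a \emph{translated} lattice in one of these polytopes (Proposition~\ref{prop:voronoi}).

Several other ingredients have a history. Voronoi graphs of spherical surfaces are studied in \cite{MP19}. Intersection angles of maximal discs were used as coordinates by Thurston (see \cite{KP}) and by Rivin \cite{Ri}. They are the arguments of the cross-ratios of Fock and Goncharov \cite{FG}, a fact used in \cite{GM} to construct projective structures. Adding $2\pi$ to such an angle is a grafting, as in \cite{Go87,Ba}. Integer metrics on ribbon graphs were counted by Norbury \cite{No}.

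\subsection{Illustrative example: tori with one conical point}\label{subsec:ex}

We run through the argument for $(g,n)=(1,1)$, referring to later sections for the general statements. Write $a=2m+\epsilon$ with $m\in\Z$ and $0<|\epsilon|<1$. Witten's formula \eqref{eq:witten} gives $Z_{1,1}(a)=|\epsilon|/4$.

There is one trivalent ribbon graph $G$. It has three edges and six automorphisms. A generic monodromy $\rho$ assigns to the edges three cross-ratios $X_e$, whose product is $e^{\ii\pi a}$ (Lemma~\ref{lem:parity}). They are non-real for almost every $\rho$. Otherwise, by symmetry and by analyticity on the connected space of monodromies, all three would be real everywhere, while their product is not. So the graph with a $4$-valent vertex, which requires $X_e>0$, does not contribute. Write $\arg X_e=2\pi\alpha_e$ with $0<\alpha_e<1$, and let $\sigma=\alpha_1+\alpha_2+\alpha_3$. Then $\sigma\in\epsilon/2+\Z$.

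By Proposition~\ref{prop:voronoi}, the tori with monodromy $\rho$ and Voronoi graph $G$ correspond to the solutions of
\[
2(x_1+x_2+x_3)=a,\qquad x_e\in\alpha_e+\Z_{\ge0}.
\]
The same proposition provides a torus with $x=\alpha$, of cone angle $4\pi\sigma$. The Gauss--Bonnet formula then gives $\sigma>1/2$. The mirror image of $\rho$ has shifts $1-\alpha_e$, so also $\sigma<5/2$. Hence $\sigma$ equals $1+\epsilon/2$ or $2+\epsilon/2$, and the number of solutions is $\binom{m+1}2$ or $\binom m2$ respectively.

Flipping an edge of $G$ gives an isomorphic graph and replaces $\alpha_e$ by $1-\alpha_e$ (Lemma~\ref{lem:flip}). The measure on monodromies is invariant under the mapping class group, so the mean of $\alpha_e$ is $1/2$. The two values of $\sigma$ therefore have probabilities $(1+\epsilon)/2$ and $(1-\epsilon)/2$, and
\begin{equation}\label{eq:torus}
\Vol\MS_{1,1}(a)=\frac{Z_{1,1}(a)}6\left(\frac{1+\epsilon}2\binom{m+1}2+\frac{1-\epsilon}2\binom m2\right)=\frac{|\epsilon|}4\cdot\frac{a^2-\epsilon^2}{48}.
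\end{equation}
We recognize $N_{1,1}(a)=a^2/48$. The absence of a linear term comes from the flip, and this persists in general.

\subsection{Outline of the paper}

Section~\ref{sec:formula} contains the definitions and the two main theorems. Section~\ref{sec:polytopes} describes the facets of the polytopes of metrics, including on the walls. In section~\ref{sec:counting} we identify spherical surfaces with lattice points. Section~\ref{sec:facets} shows that the contributions of the facets to the lattice count cancel. Section~\ref{sec:degen} finds and counts the degenerate graphs. These results are combined in section~\ref{sec:global}. Section~\ref{sec:appl} gives applications and a conjecture.

\section{Volume formula}\label{sec:formula}

\subsection{Monodromy and volume normalization}

Let $\Sigma$ be a closed oriented surface of genus $g$ with marked points $z_1,\dots,z_n$. Let $\dot\Sigma$ be their complement and $\Mod$ the pure mapping class group. Then $\MS_{g,n}(\ua)=\cT(\ua)/\Mod$, where $\cT(\ua)$ is the space of spherical metrics of type $\ua$ on $\Sigma$ up to isotopy.

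A \emph{lift of $z_i$} is a component of the preimage, in the universal cover of $\dot\Sigma$, of a small punctured disc around $z_i$. Its stabilizer in $\pi_1(\dot\Sigma)$ is generated by a positive loop $c_i$ around $z_i$. We identify the sphere $S^2$ with the space of lines in $\C^2$.

\begin{defi}
A \emph{framed representation} is a homomorphism $\rho\colon\pi_1(\dot\Sigma)\to SO(3)$ together with an equivariant assignment of a point of $S^2$, called its \emph{framing}, to each lift of each $z_i$. We consider it up to rotations of $S^2$. We denote by $\cX(\ua)$ the set of framed representations that have a lift to $SU(2)$ in which $c_i$ acts on the corresponding line by $-e^{-\ii\pi a_i}$, for every $i$.
\end{defi}

A lift can be multiplied by a character with values $\pm1$. So $\cX(\ua)$ depends only on the class of $\ua$ modulo the lattice
\[
\LL=\{\ub\in\Z^n:\ |\ub|\text{ is even}\}.
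\]
The developing map of a spherical surface defines a framed representation, which belongs to $\cX(\ua)$ (see Proposition~\ref{prop:voronoi}). This gives a $\Mod$-equivariant map $\Mon\colon\cT(\ua)\to\cX(\ua)$.

Let $\nu$ be a finite $\Mod$-invariant Borel measure on $\cX(\ua)$. Its pull-back gives a Borel set $B\subset\cT(\ua)$ the mass
\[
\int_{\cX(\ua)}\#\big(B\cap\Mon^{-1}(\rho)\big)\,d\nu(\rho).
\]
The pull-back descends to the quotient by $\Mod$, where a surface is weighted by the inverse order of its automorphism group. We call the total mass $\Vol_\nu\MS_{g,n}(\ua)$.

We now fix the measure. Let $I=\{i:a_i\in\Z\}$ and $\Sigma'=\Sigma\setminus\{z_i:i\notin I\}$. Every $\rho\in\cX(\ua)$ factors through $\pi_1(\Sigma')$. We assume that
\begin{equation}\label{eq:assume}
k':=2g-2+n-|I|>0,
\end{equation}
since otherwise every monodromy is abelian. The irreducible $SU(2)$-representations with the prescribed conjugacy classes at the punctures form a symplectic manifold of finite volume \cite{Go84,GHJW,SL}. For $i\notin I$ the framing of $z_i$ is determined by the representation. For $i\in I$ it is an arbitrary point of $S^2$. Take the product of the Liouville measure with the uniform probability measures on these $|I|$ spheres. Push it forward to $\cX(\ua)$, and divide by the number $2^{2g}$ of lifts. We call the result the \emph{Goldman measure}.

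We write $Z_{g,n}(\ua)$ for the mass of the Goldman measure and $\Vol\MS_{g,n}(\ua)$ for the corresponding volume. When $I=\emptyset$, this is the symplectic volume of the introduction. Rescaling the symplectic form multiplies both numbers by the same constant. In the normalization of \cite{Wi}, and when no reducible representation occurs, Witten's formula reads
\begin{equation}\label{eq:witten}
Z_{g,n}(\ua)=\frac{2^{2-3g}}{\pi^{k'}}\left|\sum_{j\ge1}\frac{(-1)^{j(n+\sum_{i\in I}a_i)}}{j^{k'}}\prod_{i\notin I}\sin(\pi ja_i)\right|.
\end{equation}
The proofs of our theorems do not use this formula.

\subsection{Ribbon graphs and Kontsevich polynomials}

Let $\RG_{g,n}$ be the finite set of connected ribbon graphs of genus $g$ with $n$ labeled faces and all valencies at least $3$. For such a graph $G$, with edge set $E$, let $\per\colon\R^E\to\R^n$ be the linear map that sends edge lengths to face perimeters. Set
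\[
P_G(\ua)=\{x\in\R_{>0}^E:\ \per(x)=\ua\},\qquad F_G(\ub)=\#\big(P_G(\ub)\cap\Z^E\big).
\]
The volume $\vol$ of a polytope, or of one of its faces, is taken in its affine span. It is normalized so that the integer vectors parallel to this span form a lattice of covolume one. The \emph{Kontsevich polynomial} is
\[
N_{g,n}(\ua)=\frac1{2^{5g-6+2n}}\sum_{d_1+\dots+d_n=3g-3+n}\ \int_{\overline\cM_{g,n}}\psi_1^{d_1}\cdots\psi_n^{d_n}\ \prod_{i=1}^n\frac{a_i^{2d_i}}{d_i!}.
\]

A \emph{spine} is an isotopy class of graphs in $\dot\Sigma$, with valencies at least $3$, whose faces are discs containing one marked point each. The $\Mod$-orbits of spines are the elements of $\RG_{g,n}$, and the stabilizer of a spine $G$ is $\Aut(G)$. We choose one spine in each orbit.

Lift a spine to the universal cover of $\dot\Sigma$. A framed representation then assigns a point of $S^2$ to each lifted face.

\begin{defi}\label{def:adapted}
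A framed representation $\rho$ is \emph{adapted} to a spine $G$ if, for every lifted vertex $v$, the points of the faces around $v$ are distinct and lie on a circle in the same cyclic order. This circle bounds one disc for which the order is counterclockwise. Let $o_v$ be its center.

Orient a lifted edge $e$ from $v'$ to $v$, and let $p$ and $q$ be the points of the faces on its left and on its right. The \emph{shift} $\alpha_e(\rho)\in(0,1]$ is defined as follows: $2\pi\alpha_e$ is the counterclockwise angle at $p$ from the direction of $o_{v'}$ to the direction of $o_v$.
\end{defi}

The reflection that exchanges $p$ and $q$ fixes both centers, so $\alpha_e$ does not depend on the orientation of $e$. Let $\cX_G(\ua)\subset\cX(\ua)$ be the set of representations adapted to $G$. For $\ub\in\Z^n$, let $Z_G(\ua,\ub)$ be the Goldman measure of
\[
\{\rho\in\cX_G(\ua):\ \ua+\per(\one-\alpha(\rho))=\ub\},\qquad \one=(1,\dots,1).
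\]

\subsection{Formula}

\begin{Theorem}\label{thm:exact}
For every $\ua\in\R_{>0}^n$ satisfying \eqref{eq:assume}, the volume of $\MS_{g,n}(\ua)$ is finite, and
\[
\Vol\MS_{g,n}(\ua)=\sum_{G\in\RG_{g,n}}\frac1{|\Aut(G)|}\sum_{\ub\in\LL}Z_G(\ua,\ub)\,F_G(\ub).
\]
The coefficient $Z_G(\ua,\ub)$ depends only on $G$ and $\ub-\ua$. It vanishes unless $0\le b_i-a_i<6(2g-2+n)$ for all $i$.
\end{Theorem}

To state the second theorem we remove from $N_{g,n}$ the contribution of degenerate graphs. For a non-empty set $J\subset I$ and $s>0$, put
\begin{equation}\label{eq:T}
T_{\{j\}}(s)=\tfrac12\,\one_{s>a_j},\qquad
T_J(s)=\frac14\int_0^s t\,N_{0,|J|+1}\big(t,(a_j)_{j\in J}\big)\,dt\quad\text{if }|J|\ge2 .
\end{equation}
An \emph{attachment} is a non-empty collection $\cJ$ of disjoint non-empty subsets of $I$, together with a map $\iota\colon\cJ\to K$. Here $K$ is the complement of their union in $\{1,\dots,n\}$.

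\begin{defi}
For any subset $I\subset\{1,\dots,n\}$ satisfying \eqref{eq:assume}, define a function on $\R_{>0}^n$ by induction on $|I|$:
\begin{equation}\label{eq:NI}
N^I_{g,n}(\ua)=N_{g,n}(\ua)-\sum_{(\cJ,\iota)}\int N^{I\cap K}_{g,|K|}\big((b_i)_{i\in K}\big)\prod_{J\in\cJ}b_{\iota(J)}\,T_J(s_J)\,ds_J .
\end{equation}
The sum is over all attachments, $b_i=a_i-\sum_{\iota(J)=i}s_J$, and the integral is over the region where all $s_J$ and all $b_i$ are positive.
\end{defi}

Thus $N^\emptyset_{g,n}=N_{g,n}$. With $t_+=\max(t,0)$, the first non-trivial cases are
\[
N^{\{4\}}_{0,4}=\frac14\sum_{i=1}^4a_i^2-\frac14\sum_{i=1}^3(a_i-a_4)_+^2,\qquad
N^{\{2\}}_{1,2}=\frac{(a_1^2+a_2^2)^2-(a_1-a_2)_+^4}{384}.
\]

\begin{Theorem}\label{thm:asym}
Let $(g,n)\ne(0,3)$. There is a constant $C=C(g,n)$ such that, for every $\ua\in\R_{>0}^n$ satisfying \eqref{eq:assume} with $I=\{i:a_i\in\Z\}$,
\[
\Big|\Vol\MS_{g,n}(\ua)-Z_{g,n}(\ua)\,N^I_{g,n}(\ua)\Big|\le C\,Z_{g,n}(\ua)\,|\ua|^{d-2}.
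\]
\end{Theorem}

\begin{Remark}
No genericity is assumed: some $a_i$ may stay bounded or tend to zero, and $\ua$ may lie on any wall. For $I=\emptyset$, the polynomial $N_{g,n}(\ua)$ is bounded below by a positive multiple of $|\ua|^d$, so the relative error is $O(|\ua|^{-2})$. In the excluded case $(0,3)$, with non-integer angles, the moduli space has at most one point \cite{Er}.
\end{Remark}

\section{Polytopes of metrics on the walls}\label{sec:polytopes}

A \emph{wall} is a hyperplane $\sum_{i\in A}a_i=\sum_{i\in B}a_i$, where $A$ and $B$ are disjoint. Let $G^*$ be the dual graph of $G$, and $e^*$ the edge dual to $e$. If $G^*$ is bipartite, color the faces of $G$ black and white accordingly. The image of $\per$ is then the wall on which the black and the white perimeters have the same sum.

If $G^*$ is not bipartite, an edge $e$ is called \emph{static} when $G^*-e^*$ has a bipartite component. We use three facts about such graphs from \cite[\S3]{DGY}. Our $\vol$ is twice the volume used there.

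\begin{enumerate}
\item[(F1)] The map $\per$ is onto, and $\per(\Z^E)=\LL$. The coordinate $x_e$ is constant on the fiber $\per^{-1}(\ua)$ if and only if $e$ is static.
\item[(F2)] The function $\vol P_G(\ua)$ is the product of a continuous piecewise polynomial and of the indicator that all static edges have positive length.
\item[(F3)] (Kontsevich \cite{Kon}.) For $\ua\in\R^n_{>0}$ outside the walls,
\begin{equation}\label{eq:kon}
\sum_{G\text{ trivalent}}\frac{\vol P_G(\ua)}{|\Aut(G)|}=N_{g,n}(\ua).
\end{equation}
\end{enumerate}

A $4$-valent vertex can be resolved into two trivalent ones in two ways. They differ by a \emph{flip} of the new edge.

\begin{lemma}\label{lem:cells}
Let $(g,n)\ne(0,3)$ and $\ua\in\R^n_{>0}$.
\begin{enumerate}
\item A non-empty polytope $P_H(\ua)$ has dimension $d$ if $H$ is trivalent. It has dimension $d-1$ in the following two cases, and dimension at most $d-2$ otherwise:
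\begin{itemize}
\item[(A)] $H$ has one $4$-valent vertex, and its other vertices are trivalent;
\item[(B)] $H$ has exactly two vertices, both $4$-valent, and $H^*$ is bipartite.
\end{itemize}
\item The static edges of a trivalent graph $G$ are its loops. For any other edge, $x_e$ maps $\ker(\per)\cap\Z^E$ onto $\Z$. The function $\vol P_G$ is continuous on $\R_{>0}^n$, and \eqref{eq:kon} holds on the walls too.
\item Let $H$ be a spine of type (A) or (B) with $P_H(\ua)\neq\emptyset$. Exactly two trivalent resolutions $G_+$ and $G_-$ of $H$ have a non-empty polytope. They differ by flipping every new edge, and $P_H(\ua)$ is an open facet of both polytopes. In type (B), the two new edges have equal coordinates on the whole fiber.
\item Every facet of a non-empty polytope of a trivalent spine arises as in (3).
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $k=2g-2+n$. For some $j\ge0$, the graph $H$ has $3k-j$ edges and $2k-j$ vertices. If $H^*$ is not bipartite, the dimension is $d-j$. This gives the trivalent graphs and type (A).

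If $H^*$ is bipartite, the dimension is $d-j+1$. All valencies are then even, so $4(2k-j)\le2(3k-j)$, that is $j\ge k$. Also $n\ge2$, hence $k\ge2$. So the dimension is at most $d-1$, with equality only if $j=k=2$. This is type (B).

(2) A loop of $G$ bounds a face, so its length is some $a_i$. If $e$ is not a loop, then $G^*-e^*=(G/e)^*$ is connected, and we have just seen that it is not bipartite. So $e$ is not static. By (F1) for $G/e$, the edges other than $e$ already generate $\LL$. Hence some integer vector of $\ker(\per)$ has $x_e=1$. The indicator in (F2) equals $1$ on $\R^n_{>0}$, which gives the last claim.

(3) The fiber of a resolution contains $P_H(\ua)$, on which the old edges are positive and the new ones vanish. New edges are not loops, so by (2) their coordinates are not constant. This settles type (A).

In type (B), each new edge separates two faces of the same color, and flipping it changes this color. The black perimeters minus the white ones give $\pm2x_e\pm2x_f=0$, the signs being the colors. If the colors are equal, the polytope is empty. If they are opposite, $x_e=x_f$.

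(4) Let $Y$ be the set of edges that vanish on a facet of $P_G(\ua)$. It contains no loop. If $Y=\{e\}$, then $G/e$ is of type (A). Otherwise take distinct $e,f\in Y$. The facet spans the fiber of $H=G/e$, and $x_f$ vanishes on it. So $f$ is static in $H$.

Suppose that $f$ is a loop of $H$. It is then based at the $4$-valent vertex. It does not bound a face, because all $a_i$ are positive, so its two half-edges are opposite. Each of the other two half-edges therefore has the same face on both sides. Thus both ends of $f^*$ carry a loop of $H^*-f^*$, and no component of $H^*-f^*$ is bipartite. This is a contradiction.

So $f$ is not a loop of $H$, and $(H/f)^*$ is bipartite. By the proof of (1), $H/f$ is of type (B). In particular $G$ has four vertices, and $e$ and $f$ are disjoint. This holds for any two edges of $Y$, so $Y=\{e,f\}$.
\end{proof}

\section{Counting spherical surfaces}\label{sec:counting}

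Assumption \eqref{eq:assume} is not needed in this section or in the next.

\subsection{Cross-ratios}

Let $\rho$ be adapted to a trivalent spine $G$. This only means that the two sides of every lifted edge carry distinct points. In the notation of Definition~\ref{def:adapted}, the points around $v$ and $v'$ are $(p,q,r)$ and $(q,p,s)$, in counterclockwise order. Put
\[
X_e=-\frac{(r-p)(s-q)}{(q-r)(p-s)}\in\C^* .
\]

\begin{lemma}\label{lem:flip}
We have $X_e/|X_e|=e^{2\pi\ii\alpha_e}$. The points $p,s,q,r$ are distinct and lie on a circle in this order if and only if $X_e>0$. If $r=s$, then $X_e=-1$. If $r\ne s$, the edge obtained by flipping $e$ has cross-ratio $X_e^{-1}$.
\end{lemma}

\begin{proof}
The direction from $p$ to the center of a disc is the inward normal to that disc at $p$. So $\alpha_e$ is invariant under M\"obius maps, and we may take $p=0$ and $q=\infty$. Then $X_e=-r/s$. The discs of $v'$ and $v$ are half-planes with inward normals $\ii s$ and $-\ii r$. This gives the first three claims. The flip replaces $(p,q,r,s)$ by $(s,r,p,q)$, which inverts $X_e$.
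\end{proof}

\begin{lemma}\label{lem:parity}
Let $\rho$ be a framed representation adapted to a spine $G$. Then $\rho\in\cX(\ua)$ if and only if $\ua-\per(\alpha(\rho))\in\LL$. In that case, if $G$ is trivalent, $\prod_eX_e=e^{\ii\pi|\ua|}$.
\end{lemma}

\begin{proof}
The representation is adapted to any trivalent resolution of $G$. The old shifts are unchanged and the new ones equal $1$, so $\per(\alpha)$ changes by an element of $\LL$. We may thus assume that $G$ is trivalent.

The group $\pi_1(\dot\Sigma)$ is free, so $\rho$ has a lift to $SU(2)$. Let $\mu_i$ be the eigenvalue of $c_i$ on its framing line. Then $\rho(c_i)$ has derivative $\mu_i^{-2}$ at the framing point. Adding the angles along the boundary of face $i$ gives
\begin{equation}\label{eq:face}
e^{2\pi\ii\per_i(\alpha)}=\mu_i^{-2}.
\end{equation}

Choose equivariantly, for each lifted corner, a non-zero vector in the line of its face. We can arrange that consecutive corners of face $i$ carry the same vector, except once per turn, where the vector is multiplied by $\mu_i$. At a vertex $v$ with corner vectors $(p,q,r)$, give the half-edge between $p$ and $q$ the weight $\det(r,p)/\det(q,r)$.

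The three weights at a vertex have product $1$. The two weights of an edge $e$ have product $-X_e$, multiplied on each side of $e$ by the ratio of the two consecutive corner vectors. Take the product of all weights. Since $|E|\equiv n\pmod2$, we get
\begin{equation}\label{eq:prod}
\prod_eX_e=\prod_i(-\mu_i^{-1}).
\end{equation}

If $\mu_i=-e^{-\ii\pi a_i}$ for all $i$, then $\ua-\per(\alpha)\in\Z^n$ by \eqref{eq:face}. Its sum $|\ua|-2\sum_e\alpha_e$ is even by \eqref{eq:prod}. Conversely, let $\ua-\per(\alpha)\in\LL$. By \eqref{eq:face}, $\mu_i=-\eta_ie^{-\ii\pi a_i}$ with $\eta_i=\pm1$. By \eqref{eq:prod}, $\prod_i\eta_i=1$. So the $\eta_i$ are the values on the $c_i$ of a character with values $\pm1$, and we multiply the lift by this character.
\end{proof}

\subsection{Voronoi graphs}

On a spherical surface, let $r$ be the distance to the set of marked points. The \emph{Voronoi graph} is the set of points from which at least two segments realize this distance. We use the following facts from \cite[\S4]{MP19}. The function $r$ is everywhere smaller than $\pi$. The Voronoi graph is a spine with geodesic edges, and the valency of a vertex is the number of minimizing segments issued from it. The $i$-th face is swept out by the minimizing segments issued from $z_i$.

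\begin{prop}\label{prop:voronoi}
Let $G$ be a spine and $\rho$ a framed representation. If $\rho$ is not adapted to $G$, no surface in $\cT(\ua)$ has Voronoi graph $G$ and framed monodromy $\rho$. If $\rho$ is adapted to $G$, these surfaces are in bijection with
\[
P_G(\ua)\cap\big(\alpha(\rho)+\Z^E\big).
\]
Here $2\pi x_e$ is the angle under which $e$ is seen from the marked point on either side. In particular, $\Mon$ takes its values in $\cX(\ua)$.
\end{prop}

\begin{proof}
We first describe the building blocks. Let $p\ne q$ be points of $S^2$, and let $B$ be their bisector. This great circle separates $p$ from $-p$. So the geodesic leaving $p$ in direction $\beta$ meets $B$ at a unique distance $R(\beta)\in(0,\pi)$, and $R$ is smooth and $2\pi$-periodic. For any $x>0$, the \emph{fan} of angle $2\pi x$ that starts at $\beta_0$ is
\[
\{(\beta,r):\ \beta_0\le\beta\le\beta_0+2\pi x,\ 0\le r\le R(\beta)\},\qquad\text{with metric }dr^2+\sin^2r\,d\beta^2 .
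\]
Its \emph{base} $r=R(\beta)$ develops monotonically along $B$, with $p$ on its left.

Consider a surface with Voronoi graph $G$ and framed monodromy $\rho$. The minimizing segments from a lifted vertex $v$ develop to distinct geodesics with a common origin and a common length smaller than $\pi$. Their endpoints are the framings of the faces around $v$. So these points are distinct, and they lie in counterclockwise order on a circle around the image of $v$. Hence $\rho$ is adapted, and $v$ develops to $o_v$.

For the same reason, a lifted edge from $v'$ to $v$ develops into the bisector of the points $p$ and $q$ on its two sides. The minimizing segments on its left sweep out a fan, whose base goes from $o_{v'}$ to $o_v$. Those on its right sweep out the mirror image of this fan. If $2\pi x_e$ is their common angle, then $x_e\in\alpha_e+\Z$, and $\per(x)=\ua$. The fans are determined by $\rho$ and $x$, so the surface is too.

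Conversely, let $x\in P_G(\ua)\cap(\alpha+\Z^E)$. For each edge, take the fan at $p$ of angle $2\pi x_e$ that starts in the direction of $o_{v'}$. It ends in the direction of $o_v$. Glue it to its mirror image along the base, and glue consecutive fans of each face along their common radius.

The metric is smooth along the edges and the radii. Let $p_1,\dots,p_m$ be the points around a vertex $v$. The base that separates $p_j$ from $p_{j+1}$ arrives at $o_v$ with $p_j$ on its left. So it bisects the counterclockwise sector from the radius $o_vp_j$ to the radius $o_vp_{j+1}$. The $2m$ fans at $v$ therefore cover a neighborhood of $o_v$ exactly once, and the metric is smooth at $v$. We obtain a surface in $\cT(\ua)$ with framed monodromy $\rho$.

The coordinate $r$ is a $1$-Lipschitz function on this surface, and it vanishes at the marked points. Every point is joined to a marked point by a radial segment of length $r$. So $r$ is the distance to the marked points. Along a minimizing segment it decreases at unit speed, so such a segment is radial. Hence the Voronoi graph is $G$.

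The last claim follows from Lemma~\ref{lem:parity}, since $\ua-\per(\alpha)=\per(x-\alpha)\in\LL$.
\end{proof}

Write $\Phi_G(\rho)=\#\big(P_G(\ua)\cap(\alpha(\rho)+\Z^E)\big)$. The space $\cT(\ua)$ is partitioned according to the Voronoi graph, and the part that corresponds to $G$ has stabilizer $\Aut(G)$. This gives:

\begin{Corollary}\label{cor:sum}
For every finite $\Mod$-invariant measure $\nu$ on $\cX(\ua)$,
\[
\Vol_\nu\MS_{g,n}(\ua)=\sum_{G\in\RG_{g,n}}\frac1{|\Aut(G)|}\int_{\cX_G(\ua)}\Phi_G(\rho)\,d\nu(\rho).
\]
\end{Corollary}

\section{Counting functions near the facets}\label{sec:facets}

We need the first two terms of the Euler--Maclaurin formula for polytopes (see \cite{BV}), with an error that is uniform in the position of the facets. We include a proof.

\begin{lemma}\label{lem:EM}
Fix $d\ge2$ and finitely many linear forms on $\R^d$, each of which maps $\Z^d$ onto $\Z$. Let $h_e$ be affine functions with these linear parts. Suppose that $P=\{h_e>0\text{ for all }e\}$ is non-empty and has diameter at most $R$, where $R\ge1$. For a facet $F\subset\{h_e=0\}$, let $\alpha_F\in(0,1]$ be the least positive value of $h_e$ on $\Z^d$. Then
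\[
\#(P\cap\Z^d)=\vol P+\sum_F\Big(\frac12-\alpha_F\Big)\vol F+O(R^{d-2}),
\]
with a constant that depends only on the linear forms.
\end{lemma}

\begin{proof}
Keep one function $h_e$ for each facet, and let $\ell_e$ be its linear part. Let $Q$ be the unit cube centered at $0$, and choose $c$ with $|\ell_e|<c$ on $Q$. We have
\[
\#(P\cap\Z^d)-\vol P=\sum_{m\in\Z^d}\Big(\one_P(m)-\vol\big(P\cap(m+Q)\big)\Big).
\]
Only the points of $P'=\{h_e>-c\text{ for all }e\}$ contribute, and $P'$ has diameter $O(R)$. There are $O(R^{d-2})$ such points at which $|h_e|<c$ for two non-parallel facets.

At any other point $m\in P'$, this inequality holds for at most two facets. If it holds for two, they are opposite, and the sum of the two functions is a positive constant. These two functions are then never both negative. In all cases the term of $m$ equals $\sum_e\phi_e(h_e(m))$, where
\[
\phi_e(t)=\one_{t>0}-\vol\{q\in Q:\ t+\ell_e(q)>0\}.
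\]
The function $\phi_e$ vanishes for $|t|\ge c$.

Fix a facet $F\subset\{h_e=0\}$, and a number $t\in\alpha_F+\Z$ with $|t|<c$. The inequality of an opposite facet is automatic both on $F$ and on the slice $P'\cap\{h_e=t\}$. So this slice and a bounded translate of $F$ are defined by the same linear forms, with constants that differ by $O(1)$. The slice therefore contains $\vol F+O(R^{d-2})$ lattice points.

It remains to sum $\phi_e(t)$ over $t\in\alpha_F+\Z$. The result is $-\int_Q\lfloor\alpha_F+\ell_e(q)\rfloor\,dq$. On $Q$ the form $\ell_e$ has mean zero and is uniformly distributed modulo $1$. So the sum equals $\frac12-\alpha_F$.
\end{proof}

Let $(g,n)\neq(0,3)$, let $G$ be trivalent, and let $\rho\in\cX_G(\ua)$. By Lemma~\ref{lem:parity} and (F1), the set $\per^{-1}(\ua)\cap(\alpha+\Z^E)$ is a translate of the lattice $\ker(\per)\cap\Z^E$. By Lemma~\ref{lem:cells}(2), we can apply Lemma~\ref{lem:EM} to the functions $x_e$, where $e$ runs over the edges that are not loops. The number $\alpha_F$ is then the shift of any edge that vanishes on $F$.

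Let $H$ and $G_\pm$ be as in Lemma~\ref{lem:cells}(3). When $\rho\in\cX_{G_\pm}(\ua)$, let $\alpha_\pm$ be the shift of a new edge of $G_\pm$. In type (B) the two new edges have the same shift, because their coordinates agree on the translated lattice.

\begin{prop}\label{prop:cancel}
On all of $\cX(\ua)$ we have
\[
\one_{\cX_H}+\one_{\cX_{G_+}}\cdot\Big(\frac12-\alpha_+\Big)+\one_{\cX_{G_-}}\cdot\Big(\frac12-\alpha_-\Big)=0 .
\]
\end{prop}

\begin{proof}
We apply Lemma~\ref{lem:flip} to the new edges. If $\rho$ is adapted to $H$, it is adapted to both resolutions and $\alpha_+=\alpha_-=1$. The sum is then $1-\frac12-\frac12$.

Suppose that $\rho$ is not adapted to $H$. If it is adapted to both resolutions, then $\alpha_\pm\ne1$ and $\alpha_++\alpha_-=1$. If it is adapted to exactly one of them, then $r=s$ for a new edge of that resolution, and the shift is $\frac12$. If it is adapted to neither, all three terms vanish.
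\end{proof}

\section{Counting degenerate ribbon graphs}\label{sec:degen}

Let $I$ satisfy \eqref{eq:assume}, and let $G$ be trivalent. A bridge $e$ of $G$ has the same face on both sides. Every other face of $G$ is a face of one of the two components of $G-e$, and we call it an \emph{inner face} of that component.

\begin{defi}
A \emph{branch} of $G$ is a bridge $e$ together with a component of $G-e$ which has genus $0$ and whose inner faces all have labels in $I$. The graph $G$ is \emph{degenerate} if it has a branch.
\end{defi}

Equivalently, the arc of $\Sigma$ dual to $e$ is a loop, and it bounds a disc whose interior marked points all have labels in $I$. If $I=\emptyset$, no graph is degenerate.

\subsection{Graphs that carry spherical surfaces}

\begin{prop}\label{prop:generic}
Let $I=\{i:a_i\in\Z\}$ and let $G$ be a trivalent spine. If $G$ is degenerate, then $\cX_G(\ua)$ is empty. Otherwise $\cX_G(\ua)$ has full Goldman measure.
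\end{prop}

\begin{proof}
A representation is adapted to $G$ exactly when the two ends of each lifted dual arc have distinct framings. For the bridge of a branch, the two ends differ by a product of loops around points with integer $a_i$. This product has trivial monodromy, so the framings are equal.

Now fix a dual arc that is not of this kind. We show that its two framings differ almost everywhere. We use a standard fact: the rotation angles of $\rho$ along the curves of a pants decomposition of $\Sigma'$ form a completely integrable system, so their joint law is absolutely continuous \cite{Go86,JW}.

Suppose that the arc ends at $z_i$ with $i\in I$. Given the rest of the data, the framing of $z_i$ is uniform on $S^2$. This settles the case where the other end is a different marked point. If both ends are $z_i$, the arc is a simple closed curve in $\Sigma'$ that does not bound a disc. It is either peripheral or part of a pants decomposition. So its monodromy is almost surely non-trivial, and it almost surely moves the framing.

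Suppose that both ends are punctures of $\Sigma'$. The arc is then essential in $\Sigma'$. A regular neighborhood of the arc and of its ends is one of the pairs of pants $\Pi$ of a pants decomposition of $\Sigma'$. If the two framings agree, then $\rho(\pi_1(\Pi))$ fixes this point, so it consists of rotations about one axis. If $\Pi=\Sigma'$, this means that $\rho$ is reducible, which has measure zero by definition.

If $\Pi\neq\Sigma'$, the rotation angles along the boundary of $\Pi$ satisfy a relation $\pm t_1\pm t_2\pm t_3\in2\pi\Z$. At least one $t_j$ belongs to a curve of the decomposition, and at least one to a puncture. So the relation has probability zero, unless the same curve appears twice with opposite signs. In that case it says that $a_i\in\Z$ for a puncture of $\Sigma'$, which is false.
\end{proof}

\subsection{The contribution of degenerate graphs}

The next proposition says that $N_{g,n}$ is the completion, in the sense of \cite{DGY}, of the count of non-degenerate graphs. The proof removes planar parts to reach a core, a usual device in the enumeration of maps; see \cite{Bu} for metric maps.

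\begin{prop}\label{prop:completion}
Let $(g,n)\neq(0,3)$ and let $I$ satisfy \eqref{eq:assume}. For all $\ua\in\R_{>0}^n$,
\[
N^I_{g,n}(\ua)=\sum_{\substack{G\text{ trivalent}\\ \text{non-degenerate}}}\frac{\vol P_G(\ua)}{|\Aut(G)|}.
\]
In particular $N^I_{g,n}$ is continuous, piecewise polynomial and homogeneous of degree $d$.
\end{prop}

\begin{proof}
Call the right-hand side $W^I_{g,n}$, and set $W^\emptyset_{0,3}=1$, which agrees with \eqref{eq:kon}. It is enough to show that the functions $W$ satisfy \eqref{eq:NI}. They are continuous by Lemma~\ref{lem:cells}(2), and so are the integrals in \eqref{eq:NI} formed with them. So we only need the identity for almost every $\ua$. We obtain it by comparing measures. Since $\LL$ has index $2$ in $\Z^n$, the image under $\per$ of the Lebesgue measure on $\R_{>0}^E$ has density $\frac12\vol P_G(\ua)$.

\emph{The core.} Two branches of $G$ are nested or have no common edge. Otherwise their components would cover all the vertices of $G$. Then $g=0$ and at most one face has a label outside $I$, which contradicts \eqref{eq:assume}. Moreover, two maximal branches are not attached at the same vertex, since the third edge at that vertex would be the bridge of a larger branch.

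Remove the maximal branches. The remaining graph has valencies $2$ and $3$. It has genus $g$ and keeps all the faces with labels outside $I$, so by \eqref{eq:assume} it is not a circle. Erasing its bivalent vertices gives a trivalent graph $G_0$, the \emph{core}. A branch of $G_0$ would give a branch of $G$ that has not been removed, so $G_0$ is non-degenerate.

Conversely, attach branches at distinct interior points of the edges of a non-degenerate graph $G_0$. If a subdivided edge were the bridge of a branch, the original edge would be the bridge of a branch of $G_0$. So the attached branches are the maximal ones, and the core is $G_0$.

Thus a degenerate metric graph is equivalent to the following data, up to automorphisms of the core:
\begin{itemize}
\item an attachment $(\cJ,\iota)$;
\item a non-degenerate metric core, with faces labeled by $K$ and perimeters $b_i$;
\item for each $J\in\cJ$, a metric branch with inner faces labeled by $J$, and a point on the boundary of the face $\iota(J)$ of the core.
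\end{itemize}
This correspondence preserves the Lebesgue measure. The point attached to $J$ contributes the factor $b_{\iota(J)}$. If $s_J$ is the outer perimeter of the branch, in which the bridge is counted twice, then $a_i=b_i+\sum_{\iota(J)=i}s_J$ for $i\in K$.

\emph{The branches.} It remains to find the density of the perimeters $(s,(a_j)_{j\in J})$ of a branch. Let $h$ be the length of its bridge. If $J=\{j\}$, the rest of the branch is a loop and $s=a_j+2h$. The density is $\frac12\one_{s>a_j}$.

If $|J|\ge2$, the rest of the branch is a trivalent planar graph with $|J|+1$ faces, with a point on its outer face. Let $t$ be the perimeter of that face, so that $s=t+2h$. The graph contributes $\frac12N_{0,|J|+1}(t,(a_j)_{j\in J})\,dt$, the point contributes $t$, and $dh=\frac12ds$. In both cases we find the function $T_J$ of \eqref{eq:T}.

By \eqref{eq:kon}, the degenerate and the non-degenerate graphs together give $N_{g,n}$. This is \eqref{eq:NI}.
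\end{proof}

\section{Local to global}\label{sec:global}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Since $0<\alpha_e\le1$, the translation $x\mapsto x+\one-\alpha$ sends the positive points of $\alpha+\Z^E$ onto the positive points of $\Z^E$. Hence
\[
\Phi_G(\rho)=F_G(\ub),\qquad \ub=\ua+\per(\one-\alpha(\rho)),
\]
and $\ub\in\LL$ by Lemma~\ref{lem:parity}. Corollary~\ref{cor:sum} now gives the formula. A face has at most $2|E|\le6(2g-2+n)$ sides, which gives the bound on $b_i-a_i$. So the sum is finite, and each coefficient is at most $Z_{g,n}(\ua)$. Finally, $\ub-\ua$ determines the class of $\ua$ modulo $\LL$, and hence $\cX(\ua)$ with its measure.
\end{proof}

We prove Theorem~\ref{thm:asym} through a statement that holds for every invariant measure.

\begin{Theorem}\label{thm:general}
Let $(g,n)\ne(0,3)$, let $\ua\in\R^n_{>0}$, and let $\nu$ be a finite $\Mod$-invariant measure on $\cX(\ua)$. Then
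\[
\Vol_\nu\MS_{g,n}(\ua)=\sum_{G\text{ trivalent}}\frac{\nu(\cX_G(\ua))\,\vol P_G(\ua)}{|\Aut(G)|}+O\big(\nu(\cX(\ua))\,|\ua|^{d-2}\big),
\]
with a constant that depends only on $g$ and $n$.
\end{Theorem}

\begin{proof}
If $|\ua|\le1$, the moduli space is empty and $\vol P_G(\ua)=O(|\ua|^d)$, so the claim holds. Let $|\ua|>1$. All the polytopes have diameter $O(|\ua|)$. We estimate each term of Corollary~\ref{cor:sum}, uniformly in $\rho$, according to Lemma~\ref{lem:cells}(1).

For a trivalent graph, Lemma~\ref{lem:EM} gives
\[
\Phi_G(\rho)=\vol P_G(\ua)+\sum_F\Big(\frac12-\alpha_F(\rho)\Big)\vol F+O(|\ua|^{d-2}).
\]
Let $H$ be of type (A) or (B), with a non-empty polytope, and let $\rho\in\cX_H(\ua)$. The points counted by $\Phi_H$ lie in the translated lattice of $G_+$, on the hyperplane where the new edges vanish. These edges have shift $1$, so this hyperplane does meet the lattice, by Lemma~\ref{lem:cells}(2). Hence
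\[
\Phi_H(\rho)=\vol P_H(\ua)+O(|\ua|^{d-2}).
\]
For every other graph, $\Phi_H(\rho)=O(|\ua|^{d-2})$.

By Lemma~\ref{lem:cells}(4), the facet terms form a sum over the $\Mod$-orbits of pairs $(G,H)$, where $G$ is one of the two spines $G_\pm$ attached to $H$. Each pair is weighted by the inverse order of its stabilizer. Since $\nu$ is invariant, we may group these terms according to $H$. All the terms of order $d-1$ then add up to
\[
\sum_H\frac{\vol P_H(\ua)}{|\Aut(H)|}\int_{\cX(\ua)}\left(\one_{\cX_H}+\one_{\cX_{G_+}}\Big(\frac12-\alpha_+\Big)+\one_{\cX_{G_-}}\Big(\frac12-\alpha_-\Big)\right)d\nu .
\]
This is zero by Proposition~\ref{prop:cancel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
Apply Theorem~\ref{thm:general} to the Goldman measure. By Proposition~\ref{prop:generic}, $\nu(\cX_G(\ua))$ equals $0$ for degenerate graphs and $Z_{g,n}(\ua)$ for the others. Proposition~\ref{prop:completion} evaluates the remaining sum.
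\end{proof}

\section{Applications and conjectures}\label{sec:appl}

In this section $(g,n)\ne(0,3)$.

\subsection{Conformal structure of a random spherical surface}

Given a metric ribbon graph $(G,x)$, glue a half-infinite flat cylinder to each face. This defines a point $\operatorname{St}(G,x)\in\cM_{g,n}$, its \emph{Strebel surface}. It does not change when $x$ is rescaled.

\begin{Theorem}\label{thm:equi}
Let $\ua$ tend to infinity in one class modulo $\LL$, on which \eqref{eq:assume} holds and $Z_{g,n}>0$. Suppose that $\ua/|\ua|\to\ub\in\R_{>0}^n$ and that $N^I_{g,n}(\ub)>0$; the latter is automatic if $I=\emptyset$. Choose a surface in $\MS_{g,n}(\ua)$ according to the normalized volume. Then the law of its conformal structure converges weakly to
\[
\frac1{N^I_{g,n}(\ub)}\sum_{\substack{G\text{ trivalent}\\ \text{non-degenerate}}}\frac1{|\Aut(G)|}\,\operatorname{St}(G,\cdot)_*\big(\vol|_{P_G(\ub)}\big).
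\]
For $I=\emptyset$ this is Kontsevich's measure on $\cM_{g,n}$, normalized to have mass one.
\end{Theorem}

\begin{proof}
Fix a trivalent spine $G$ and an adapted $\rho$. Let $S(x)$ be the surface of Proposition~\ref{prop:voronoi}. We claim that if $x/|\ua|\to y\in P_G(\ub)$, then $S(x)$ converges to $\operatorname{St}(G,y)$ in $\cM_{g,n}$.

On a fan put $u=\log\cot(r/2)$. The metric becomes $\sin^2r\,(du^2+d\beta^2)$. So the fan is conformally a part of a vertical strip, of the form $u\ge h(\beta)$. The function $h$ is smooth and periodic, and up to translation it depends only on $\rho$ and on the edge. Choose $c>\max|h|$, valid for all edges. Map each vertical segment $[h(\beta),c]$ affinely onto $[0,c]$, and use the identity for $u\ge c$.

These maps glue to a homeomorphism from $S(x)$ to $\operatorname{St}(G,x)$. Its dilatation is bounded in terms of $\rho$ alone, and it is conformal outside a neighborhood of the graph of width $c$. Rescale by $|\ua|$, and compose with the piecewise affine map to $\operatorname{St}(G,y)$, whose dilatation tends to $1$. Then $S(x)$ is given by a Beltrami coefficient on the fixed surface $\operatorname{St}(G,y)$. This coefficient is bounded by a constant smaller than $1$, and it tends to $0$ almost everywhere. The normalized solutions of the Beltrami equation then converge to the identity \cite[\S I.4]{Le}. This proves the claim.

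Let $f$ be a bounded continuous function on $\cM_{g,n}$. By the claim and by convergence of Riemann sums,
\[
|\ua|^{-d}\sum_{x\in P_G(\ua)\cap(\alpha+\Z^E)}f(S(x))\longrightarrow\int_{P_G(\ub)}f(\operatorname{St}(G,y))\,d\vol(y).
\]
The left-hand side is bounded uniformly in $\rho$, so we may integrate over $\cX_G(\ua)$, which does not change along the sequence. Non-trivalent graphs contribute $O(|\ua|^{d-1})$ to the volume. We conclude by Proposition~\ref{prop:generic} and Theorem~\ref{thm:asym}.
\end{proof}

\subsection{Finite monodromy and Hurwitz numbers}

Corollary~\ref{cor:sum} and Theorem~\ref{thm:general} apply to the counting measure on a finite $\Mod$-orbit. They then count spherical surfaces with a given finite monodromy.

For example, let $n\ge3$, and let all $a_i\ge2$ be integers with $\sum_i(a_i-1)$ even. The trivial representation, framed by $n$ distinct points, is a fixed point of $\Mod$ in $\cX(\ua)$. The corresponding surfaces are the connected covers of the sphere with a single ramification point, of index $a_i$, over the $i$-th point, and no other ramification. Their weighted number is therefore
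\[
\sum_G\frac{\vol P_G(\ua)}{|\Aut(G)|}+O(|\ua|^{d-2}),
\]
where $G$ runs over the trivalent graphs in which no edge has the same face on both sides. For $(g,n)=(0,4)$ this number is known, when non-zero, to be $\min_ia_i(\frac12|\ua|-a_i)$ \cite{LO}. It is indeed quadratic, with no linear term.

\subsection{Polynomiality}

By Theorem~\ref{thm:exact}, on each class modulo $\LL$ the volume is a fixed linear combination of translates of the counting functions $F_G$. So it is a piecewise quasi-polynomial on that class. With one conical point it is a polynomial.

\begin{Corollary}\label{cor:one}
Let $n=1$ and $g\ge1$. On each class of $a>0$ modulo $2$ that satisfies \eqref{eq:assume}, the volume is a polynomial in $a$ of the form
\[
\Vol\MS_{g,1}(a)=\frac{Z_{g,1}(a)\,a^{6g-4}}{2^{5g-4}\,24^g\,g!\,(3g-2)!}+\big(\text{terms of degree at most }6g-6\big).
\]
\end{Corollary}

\begin{proof}
Let $\sigma=\sum_e\alpha_e$ and $j=a/2-\sigma\in\Z$. Then $\Phi_G(\rho)$ is the number of ways to write $j$ as an ordered sum of $|E|$ non-negative integers. Since $j>-|E|$, this number is the polynomial $\binom{j+|E|-1}{|E|-1}$, even when $j$ is negative. So the volume is a polynomial by Corollary~\ref{cor:sum}. Its two top coefficients are given by Theorem~\ref{thm:asym} and by $\int_{\overline\cM_{g,1}}\psi_1^{3g-2}=1/(24^gg!)$.
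\end{proof}

Each function $F_G$ is only piecewise quasi-polynomial, but their weighted sum is a quasi-polynomial in the squares of the perimeters \cite{No}. We expect a similar cancellation here.

\begin{conj}\label{conj}
On each class modulo $\LL$ with no integer coordinate, $\Vol\MS_{g,n}(\ua)$ is a polynomial in $a_1^2,\dots,a_n^2$ of degree at most $3g-3+n$.
\end{conj}

Formula \eqref{eq:torus} proves the conjecture for $(g,n)=(1,1)$. Theorem~\ref{thm:asym} confirms it for the terms of orders $d$ and $d-1$ in all cases. For $n=1$, Corollary~\ref{cor:one} proves polynomiality in $a$, and only the parity of the lower terms remains open.

\end{document}
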